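\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\p}{\partial}
\newcommand{\rmd}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T_L}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathsf L}
\newcommand{\su}{\mathsf u}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title{The Feynman--Lagerstrom criterion for large data and the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

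\begin{document}

\begin{abstract}
Consider steady viscous flow in a smooth, simply connected planar vessel whose wall slides with a positive velocity. Feynman and Lagerstrom (1956) proposed that the constant vorticity of the inviscid limit is the value for which Prandtl's equations have a periodic solution. Drivas, Iyer and Nguyen constructed this solution when the wall velocity is a small perturbation of an Euler slip, and conjectured that it governs the Navier--Stokes limit. We prove their conjecture and remove the smallness assumption. The periodic layer is unique for all data. It exists under an explicit condition on the oscillation of the data, which we show to be sharp. Moreover, a layer exists if and only if there are steady Navier--Stokes solutions of vanishing viscosity which stay bounded and do not stall near the wall. All such solutions converge to the Euler flow with the selected vorticity. The proofs combine Sturm's theory of zeros for the linearized layer with an exponential homogenization estimate for the vorticity.
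\end{abstract}

\maketitle

\section{Introduction}

We study steady flow in a bounded, simply connected domain $M\subset\R^2$ with smooth boundary of length $L$. The flow is driven by a smooth wall velocity $f>0$:
\be\label{NS}
\begin{aligned}
u^\nu\cdot\nabla u^\nu&=-\nabla p^\nu+\nu\Delta u^\nu, &\quad \nabla\cdot u^\nu&=0 &&\text{in } M,\\
u^\nu\cdot\hat n&=0, & u^\nu\cdot\hat\tau&=f &&\text{on }\p M.
\end{aligned}
\ee
Here $\hat n$ is the outer normal and $\hat\tau$ is the counterclockwise unit tangent. Near the wall we use the arclength $s\in\T=\R/L\mathbb Z$ and the distance $z={\rm dist}(x,\p M)$, and we extend $\hat\tau=\hat\tau(s)$ accordingly.

Prandtl \cite{Pr} and Batchelor \cite{Ba} found that a regular inviscid limit has constant vorticity. Gui, Xie and Xu \cite{GXX} give a proof which does not assume nested closed streamlines. The candidate limits are thus the multiples $\omega_0u_*$ of
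\[
u_*=(\p_2\psi_*,-\p_1\psi_*),\qquad -\Delta\psi_*=1\ \text{ in } M,\qquad \psi_*|_{\p M}=0 .
\]
The slip $q_e=u_*\cdot\hat\tau=\p_z\psi_*|_{\p M}$ is positive by Hopf's lemma.

\begin{question}
Which $\omega_0$ does $f$ select, and do solutions of \eqref{NS} converge to $\omega_0u_*$?
\end{question}

The answer proposed by Feynman and Lagerstrom \cite{FL}, and for the disk by Batchelor \cite{Ba} and Wood \cite{Wo}, is that the boundary layer must close up after one circuit of the wall. Let $y$ be the von Mises variable, that is, the streamfunction divided by $\sqrt\nu$. A \emph{layer} for $f$ is a pair $(\omega_0,q)$, where $\omega_0>0$ and $q$ is positive and continuous on $\HH=\T\times[0,\infty)$, which solves
\be\label{Pr}
Q_s=q\,Q_{yy},\qquad Q=q^2-\omega_0^2q_e^2,\qquad q(s,0)=f(s),\qquad \lim_{y\to\infty}\sup_s|Q|=0,
\ee
classically for $y>0$.

Kim \cite{Kim} constructed layers on the disk for nearly constant $f$. For general $M$, Drivas, Iyer and Nguyen \cite[Theorem 3]{DIN} constructed a layer for $f=q_e+\varepsilon g$ with $\varepsilon$ small, and proved uniqueness by a perturbative argument. They conjectured \cite[Conjecture 1]{DIN} that, if $\psi_*$ has a single nondegenerate critical point and $\varepsilon$ is small, then $u^\nu\rightharpoonup\omega_0u_*$ in $L^2$ along a sequence of steady solutions. The case of ellipses is announced there as work in preparation.

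For the Navier--Stokes equations, the selection principle was justified by Fei, Gao, Lin and Tao on the disk \cite{FGLT} and the annulus \cite{FGLT2}. Later results treat a disk with a point vortex \cite{CFLZ} and a channel with counter-moving walls \cite{JT}. In these works the walls are circular or flat, and the wall velocity is close to a constant. We know of no earlier result on the following question.

\begin{question}
What happens for large data, and what happens to \eqref{NS} when the wall is not circular?
\end{question}

We measure the data by the two ratios
\[
r=\frac{\min (f/q_e)}{\max (f/q_e)},\qquad \rho=\frac{\min q_e}{\max q_e}.
\]
As in \cite{DIN}, our first result allows any smooth positive $q_e$. It is proved in \S\ref{sec:layer}.

\begin{thm}[Periodic layers without smallness]\label{thm:layer}
Let $q_e$ and $f$ be smooth positive functions on $\T$.
\begin{enumerate}
\item[(i)] There is at most one layer for $f$. It is smooth, and $Q$ and all its derivatives decay exponentially in $y$. If $f_1,f_2$ both have layers and $f_1/f_2$ is not constant, then
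\be\label{comp}
\min\frac{f_1}{f_2}<\frac{\omega_0(f_1)}{\omega_0(f_2)}<\max\frac{f_1}{f_2}.
\ee
\item[(ii)] The set of $f$ having a layer is open in the $C^2$ topology. If $f_n\to f$ in $C^\infty$, each $f_n$ has a layer and $f$ has none, then $\inf q_n\to0$.
\item[(iii)] A layer exists whenever
\be\label{cond}
r^2+\rho^2\ge1.
\ee
\end{enumerate}
\end{thm}

\begin{rem}[Disks and ellipses]
On a disk $\rho=1$, so every $f>0$ has a layer. There $2q_s=Q_{yy}$, so $\int Q\,\rmd s$ is affine in $y$ and therefore vanishes. This gives Wood's formula $\omega_0^2=\fint f^2/q_e^2$. On an ellipse $\rho$ is the ratio of the axes, and \eqref{cond} says that $r$ is at least the eccentricity.
\end{rem}

Renardy \cite{Re} showed that periodic layers do not exist on a wall at rest. They can fail to exist on a moving wall as well, and \eqref{cond} is the best condition involving only $r$ and $\rho$. This is proved in \S\ref{sec:sharp}.

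\begin{thm}[Sharpness]\label{thm:sharp}
Let $r_0,\rho_0\in(0,1)$ and $r_0^2+\rho_0^2<1$. There are a domain $M$ with analytic boundary and a smooth $f>0$ such that $r=r_0$, $\rho>\rho_0$, and $f$ has no layer.
\end{thm}

We now return to \eqref{NS}. Call a sequence of solutions with $\nu\to0$ \emph{attached} if there are $\Lambda,d>0$, independent of $\nu$, such that
\be\label{att}
|u^\nu|\le\Lambda\quad\text{and}\quad u^\nu\cdot\hat\tau\ge1/\Lambda\qquad\text{on }\{z\le d\}.
\ee
Given a layer, define its velocity profile by $U(s,Z)=q(s,y)$, where $Z=\int_0^y\rmd y'/q(s,y')$. Let $\chi(z)$ be a smooth cutoff which equals one near $z=0$ and has small support. The next two theorems are proved in \S\ref{sec:suff} and \S\ref{sec:nec}.

\begin{thm}[The criterion is sufficient]\label{thm:suff}
Suppose that $f$ has a layer $(\omega_0,q)$. There are $C,\gamma>0$ such that, for all small $\nu$, problem \eqref{NS} has a smooth solution $u^\nu$, with vorticity $\omega^\nu$, satisfying in $M$
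\begin{align*}
\big|u^\nu-\omega_0u_*-\chi(z)\big(U(s,z/\sqrt\nu)-\omega_0q_e(s)\big)\hat\tau\big|&\le C\sqrt\nu,\\
|\omega^\nu-\omega_0|&\le C\sqrt\nu+C\nu^{-1/2}e^{-\gamma z/\sqrt\nu}.
\end{align*}
These solutions are attached, and $\|u^\nu-\omega_0u_*\|_{L^2(M)}\le C\nu^{1/4}$.
\end{thm}

\begin{thm}[The criterion is necessary]\label{thm:nec}
If \eqref{NS} has an attached sequence of solutions, then $f$ has a layer $(\omega_0,q)$, and $u^\nu\to\omega_0u_*$ in $L^2(M)$ along that sequence.
\end{thm}

Neither theorem assumes that the data are small, or anything about the critical points of $\psi_*$.

\begin{cor}[The Drivas--Iyer--Nguyen conjecture]
Let $f=q_e+\varepsilon g$ with $g$ smooth, and suppose
\[
|\varepsilon|\,\|g/q_e\|_{L^\infty}<\frac{1-\sqrt{1-\rho^2}}{1+\sqrt{1-\rho^2}}.
\]
Then the conclusions of Theorem \ref{thm:suff} hold. In particular, Conjecture 1 of \cite{DIN} is true on every smooth, bounded, simply connected domain, with strong convergence and without the single eddy hypothesis.
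\end{cor}

Indeed, the assumption gives $f>0$ and \eqref{cond}. For small $\varepsilon$, uniqueness identifies our $\omega_0$ with the constant in \cite[Theorem 3]{DIN}.

\begin{rem}[What is not claimed]
We say nothing about sequences which violate \eqref{att}. For the data of Theorem \ref{thm:sharp} every sequence does so, and we do not identify the limit. When \eqref{cond} fails, particular data may still have a layer, and Theorem \ref{thm:suff} then applies.
\end{rem}

Two observations replace smallness. First, the linearization of \eqref{Pr} is never degenerate once $\omega_0$ is counted among the unknowns. We deduce this from Angenent's theorem on zeros of parabolic equations \cite{An}. Second, the vorticity becomes constant at an exponential rate across the closed streamlines next to the wall, whatever the flow does further inside.

Several other ingredients are borrowed. The scheme of a high-order expansion, with constant outer vorticity, followed by a linear estimate is that of \cite{FGLT}. The multiplier in \S\ref{sec:stab} comes from the positivity estimate of Guo and Nguyen \cite{GN}. Cutoffs that are constant on streamlines, and a compactness argument for the linearized operator, were used by Jia and Tao \cite{JT} for small data in a channel. The equation for the flow angle in \S\ref{sec:nec} is the viscous form of one used by Hamel and Nadirashvili \cite{HN}.

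\section{The periodic Prandtl equation and its linearization}

Let $\cE$ be the class of smooth functions on $\HH$ all of whose derivatives are $O(e^{-\gamma y})$ for some common $\gamma>0$. Throughout, $\gamma$ is a small positive constant which may decrease from line to line. Standard parabolic estimates are taken from \cite{LSU,Li}. We shall use the scaling
\be\label{scale}
(\omega_0,q)\text{ is a layer for }f\quad\Longleftrightarrow\quad \big(1,\ \omega_0^{-1}q(s,\sqrt{\omega_0}\,y)\big)\text{ is a layer for }f/\omega_0 .
\ee

\subsection{Regularity and decay}

\begin{lem}\label{lem:reg}
Every layer satisfies $\min_sQ(s,0)\le Q\le\max_sQ(s,0)$, and $Q,\ q-\omega_0q_e\in\cE$. The rate and the constants are uniform if $f$ stays bounded in $C^\infty$ while $\omega_0$ and $\inf q$ stay in a compact subset of $(0,\infty)$.
\end{lem}

\begin{proof}
For $\epsilon>0$, the functions $\pm Q-\epsilon\sqrt{1+y}$ are strict subsolutions of $\p_s-q\p_y^2$ and tend to $-\infty$. By periodicity, their maxima over $y\ge y_0$ are attained at $y=y_0$. Hence, for $y\ge y_0$, $Q$ lies between $m_-(y_0)=\min_sQ(s,y_0)$ and $m_+(y_0)=\max_sQ(s,y_0)$. In particular $m_-\le0\le m_+$.

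The equation is uniformly parabolic. Apply the Krylov--Safonov Harnack inequality to $Q-m_-(y_0)$ and to $m_+(y_0)-Q$. By periodicity it compares any two points of the circle $y=y_0+1$. So $m_+-m_-$ shrinks by a fixed factor over each unit interval, and $|Q|\lesssim e^{-\gamma y}$. H\"older and Schauder estimates bound all derivatives of $q$ up to the boundary. Local estimates for the linear equation $Q_s=qQ_{yy}$ then give the decay of the derivatives of $Q$.
\end{proof}

\subsection{Nondegeneracy}

Consider an operator
\be\label{Lop}
\cL=\p_s-a\,\p_y^2-V,\qquad a>0,\quad a-a_\infty\in\cE,\quad V\in\cE,
\ee
where $a_\infty(s)$ is smooth and positive. We use the parabolic H\"older spaces
\[
E=e^{-\gamma y}C^{5/4,5/2}_{s,y}(\HH),\qquad Y=e^{-\gamma y}C^{1/4,1/2}_{s,y}(\HH)\times C^{5/4}(\T).
\]

\begin{prop}\label{prop:nondeg}
Let $k\in C^\infty(\T)$, $k\ge0$, $k\not\equiv0$. For all small $\gamma>0$, the map
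\[
(W,c)\mapsto(\cL W,\ W|_{y=0}-ck)
\]
is an isomorphism from $E\times\R$ onto $Y$. If the data lie in $\cE\times C^\infty(\T)$, then $W\in\cE$.
\end{prop}

We need the following form of Angenent's theorem \cite[Theorems C and D]{An}; see \cite[Lemma 2.1]{DLZ}.

\smallskip
\noindent{\bf (Z)} {\it Let $\cL W=0$ on $[s_0,s_1]\times[0,R]$, with $W(s,0)=0$ and $W(s,R)\neq0$ for all $s$. Then the number of zeros of $W(s,\cdot)$ in $[0,R]$ is finite and nonincreasing for $s>s_0$. It drops strictly across any $s$ at which there is a multiple zero in $[0,R]$.}

\begin{proof}[Proof of Proposition \ref{prop:nondeg}]
The operator $TW=(\cL W,W|_{y=0})$ from $E$ to $Y$ has index $-1$; see Appendix \ref{app}. Its extension $\hat T$ to $\hat E=E\oplus{\rm span}\{1,y\}$ therefore has index $1$. Put
\[
K=\ker\hat T,\qquad K_0=K\cap E,\qquad n_0=\dim K_0,\qquad n_1=\dim K-n_0.
\]
With $m=a_\infty/a$, let $\cL^*=-\p_s-a\p_y^2-(V+m_s/m)$. After reversing $s$, this is again of the form \eqref{Lop}. Define $K^*,K_0^*,n_0^*,n_1^*$ in the same way. If $\varphi\in K^*$, $W\in\hat E$, and one of the two lies in $E$, integration by parts gives
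\be\label{green}
\iint_\HH m\,\varphi\,\cL W+\int_{\T}a_\infty W\varphi_y\big|_{y=0}\,\rmd s=0 .
\ee
Thus $K_0^*$ supplies $n_0^*$ independent functionals which vanish on the range of $\hat T$. That range has codimension $n_0+n_1-1$, so $n_0+n_1-1\ge n_0^*$. By symmetry $n_0^*+n_1^*-1\ge n_0$. Adding these,
\be\label{count}
n_1+n_1^*\ge2.
\ee

Suppose $n_1\ge1$ and take $\phi\in K\setminus K_0$. It has no zeros for large $y$. Its number of zeros is periodic in $s$, so by (Z) it has no multiple zero. In particular
\be\label{simple}
\phi_y(s,0)\ne0\qquad\text{for all }s .
\ee
If $\phi_0\in K_0$, then \eqref{simple} holds for $\phi+t\phi_0$ for every $t\in\R$. Hence $\p_y\phi_0(s,0)=0$ for all $s$. If $\phi_0(s',R)\ne0$ at some point, then (Z) makes a finite number of zeros drop at every $s$ near $s'$, which is impossible. So $K_0=0$. By \eqref{simple} the functional $\phi\mapsto\phi_y(0,0)$ is now injective on $K$, and $n_1=1$.

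The same reasoning applies to $\cL^*$, and \eqref{count} forces $n_1=n_1^*=1$ and $n_0=n_0^*=0$. Thus $T$ is injective and its range has codimension one. For $0\neq\varphi\in K^*$, the function $\varphi_y(s,0)$ has a strict sign. So \eqref{green} shows that $(0,k)$ is not in the range of $T$, and the map is an isomorphism. The last assertion follows from local Schauder estimates.
\end{proof}

\section{Proof of Theorem \ref{thm:layer}: Uniqueness and existence of the layer}\label{sec:layer}

\subsection{Uniqueness and comparison}
Let $f_1,f_2$ have layers with vorticities $\omega_1,\omega_2$, and suppose $f_1/\omega_1\ge f_2/\omega_2$. Normalize both layers by \eqref{scale}. The difference $W=Q_1-Q_2\in\cE$ solves
\[
W_s-q_1W_{yy}-\frac{\p_y^2Q_2}{q_1+q_2}\,W=0,\qquad W|_{y=0}=k:=\frac{f_1^2}{\omega_1^2}-\frac{f_2^2}{\omega_2^2}\ge0 .
\]
By Proposition \ref{prop:nondeg}, first $k\equiv0$ and then $W\equiv0$. Taking $f_1=f_2$ gives uniqueness. If \eqref{comp} fails, then $f_1/\omega_1$ and $f_2/\omega_2$ are ordered, hence equal, so $f_1/f_2$ is constant. Together with Lemma \ref{lem:reg}, this proves (i). Comparing with the trivial layer $(1,q_e)$, we also obtain
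\be\label{omegabd}
\min(f/q_e)\le\omega_0\le\max(f/q_e).
\ee

\subsection{Openness and compactness}
By \eqref{scale}, a zero of the map
\[
E\times\R\ni(Q,\mu)\mapsto\Big(Q_s-\sqrt{q_e^2+Q}\;Q_{yy},\ \ Q|_{y=0}+q_e^2-\mu f^2\Big)\in Y
\]
with $q_e^2+Q>0$ and $\mu>0$ gives a layer with $\omega_0=\mu^{-1/2}$. Every layer arises in this way for small $\gamma$. At a zero, the differential is $(W,c)\mapsto(\cL W,W|_{y=0}-cf^2)$, where
\be\label{Llin}
\cL=\p_s-q\,\p_y^2-\frac{Q_{yy}}{2q}.
\ee
Proposition \ref{prop:nondeg} and the implicit function theorem give openness.

If $f_n\to f$ and $\inf q_n$ is bounded below along a subsequence, then \eqref{omegabd}, Lemma \ref{lem:reg} and the Arzel\`a--Ascoli theorem produce a layer for $f$. This proves (ii).

\subsection{Continuation}
Let $\lambda=\max(f/q_e)$. We may assume that $f/q_e$ is not constant. Since $\rho^2q_e^2\le\min q_e^2$, condition \eqref{cond} gives
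\be\label{cond2}
f^2\ge r^2\lambda^2q_e^2\ge(1-\rho^2)\lambda^2q_e^2\ge\lambda^2\big(q_e^2-\min q_e^2\big).
\ee
Put $f_t^2=(1-t)\lambda^2q_e^2+tf^2$. This family is nonincreasing in $t$, and $f_0$ has a trivial layer. Suppose that layers $(\omega_t,q_t)$ exist for $0\le t<t_*\le1$, and fix $t_0\in(0,t_*)$. By \eqref{comp}, $\omega_t\le\omega_{t_0}<\lambda$ for $t\ge t_0$. Lemma \ref{lem:reg} and \eqref{cond2} then yield
\[
q_t^2\ \ge\ \min_s\Big(f_t^2-\omega_t^2\big(q_e^2-\min q_e^2\big)\Big)\ \ge\ \big(1-\omega_{t_0}^2/\lambda^2\big)\min f^2>0 .
\]
By (ii), there is a layer at $t_*$ and for nearby $t$. So there is one at $t=1$, which proves (iii). \qed

\section{Proof of Theorem \ref{thm:sharp}: Sharpness}\label{sec:sharp}

We put a tiny bump on a disk, and slow the wall just upstream of it. Write $r=r_0$, and choose $\rho_1>\rho_0$ with $r^2+\rho_1^2<1$. For $\ell>0$ let $M=G(\mathbb D)$, where $\mathbb D$ is the unit disk and
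\[
G'(\zeta)=2+\frac{2(\rho_1^{-1}-1)\ell}{1+\ell-\zeta}.
\]
Since ${\rm Re}\,G'>0$ near $\overline{\mathbb D}$, the map $G$ is injective on $\overline{\mathbb D}$ and $\p M$ is analytic. We have $2\le|G'|\le G'(1)=2/\rho_1$, and $G'\to2$ away from $\zeta=1$ as $\ell\to0$.

Now $-\Delta(\psi_*\circ G)=|G'|^2\to4$ in every $L^p$ with $p<\infty$. Hence $\psi_*\circ G\to1-|\zeta|^2$ in $C^1(\overline{\mathbb D})$, and $q_e\circ G=(2+o(1))/|G'|$ uniformly. Place $s=0$ at $G(1)$. As $\ell\to0$,
\[
L\to4\pi,\quad \max q_e\to1,\quad \min q_e\to\rho_1,\quad q_e(0)\to\rho_1,
\]
and $q_e\to1$ uniformly on $|s|\ge\sigma$ for each $\sigma>0$.

Let $f=\beta q_e$, where $r\le\beta(s)\le1$ is smooth, $\beta=r$ for $|s|\le\eta/2$, and $\beta=1$ for $|s|\ge\eta$. The number $\eta\in(0,1/2)$ is fixed below. Suppose that layers exist along a sequence $\ell\to0$. By \eqref{omegabd} we may assume $\omega_0\to\omega\in[r,1]$. Lemma \ref{lem:reg} gives
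\[
(r^2-\omega_0^2)\max q_e^2\le Q\le(1-\omega_0^2)\max q_e^2.
\]
So for each fixed $\sigma\in(0,\eta/4)$ and small $\ell$,
\be\label{sharpbd}
|Q|\le2,\qquad q\le2,\qquad q\ge r/2\ \text{ for }|s|\ge\sigma .
\ee

\subsection{The vorticity is close to one}
Let $t=s+\eta\in[0,L]$, $\alpha=r/8$, and
\[
\Gamma=\min\Big\{1,\Big(\frac{3\eta}{t+\eta}\Big)^\alpha\Big\}\exp\Big(-\frac{y^2}{8(t+\eta)}\Big).
\]
Taking left derivatives at $t=2\eta$, we find from \eqref{sharpbd} that
\[
\Gamma_t-q\Gamma_{yy}\ge\frac{\Gamma}{t+\eta}\Big(\frac q4-\alpha\mathbf 1_{t>2\eta}\Big)\ge0.
\]
Let $\theta(t)$ be a cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Since $\Gamma\lesssim\eta^\alpha e^{-y}$ for $1\le t\le2$, the function
\[
\bar P=4\theta\Gamma+C_0\eta^\alpha(1-e^{-y})
\]
is a strict supersolution for a suitable $C_0=C_0(r)$.

Let $b=(1-\omega_0^2)\min_{|s|\ge\eta}q_e^2$ and $P=b-Q$. Then $P\le\bar P$ at $y=0$. Also $P$ is periodic, while $\bar P(L,\cdot)\le\bar P(0,\cdot)$. A positive maximum of $P-\bar P-\epsilon y$ would therefore be attained at a point with $t>0$ and $y>0$, which is impossible. So $P\le\bar P$. Letting $y\to\infty$ and then $\ell\to0$ gives $1-\omega^2\le C_0\eta^\alpha$. We fix $\eta$ so small that this implies
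\be\label{gap}
\omega^2(1-\rho_1^2)>r^2 .
\ee

\subsection{The fluid stalls at the bump}
Let $b'=\max\{Q(s,0):-\eta/2\le s\le-\sigma\}$, so that $b'=r^2-\omega^2+o(1)$. On this interval, the function
\[
b'+4\,{\rm erf}\Big(y\big/\sqrt{2r(s+\eta/2)}\Big)
\]
is a supersolution, because it is concave in $y$ and $q\ge r/2$. Hence $Q(-\sigma,y)\le b'+Cy$, with $C=C(r,\eta)$.

On $-\sigma\le s\le0$ we use only $q\le2$, and compare $Q$ with the supersolution
\[
b'+Cy+4\exp\big(2(s+\sigma)/\sigma-y/\sqrt\sigma\big).
\]
This gives
\[
q(0,\sigma^{1/4})^2\le r^2-\omega^2(1-\rho_1^2)+C\sigma^{1/4}+4\exp(2-\sigma^{-1/4})+o(1).
\]
By \eqref{gap}, the right side is negative if $\sigma$, and then $\ell$, is small. This contradiction shows that there is no layer for small $\ell$. \qed

\section{Proof of Theorem \ref{thm:suff}: Sufficiency}\label{sec:suff}

\subsection{Approximation and stability}
Put $\delta=\sqrt\nu$, $u^\nu=(\p_2\psi,-\p_1\psi)$ and $\{a,b\}=\p_2a\,\p_1b-\p_1a\,\p_2b$. Then \eqref{NS} is equivalent to
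\be\label{stream}
\cN(\psi):=\{\psi,\Delta\psi\}-\delta^2\Delta^2\psi=0,\qquad \psi|_{\p M}=0,\qquad\psi_z|_{\p M}=f .
\ee
Fix a small $d>0$. We call $\{z\le d\}$ the \emph{collar}, and write $M'=\{z>d\}$. We take $0\le\chi\le1$, with $\chi=1$ for $z\le d/2$ and with support in $z<d$. Let $\kappa$ be the curvature and $J=1-\kappa z$. In the collar,
\[
\rmd x=J\,\rmd s\,\rmd z,\qquad \{a,b\}=J^{-1}(a_zb_s-a_sb_z),\qquad \Delta=\p_z^2+J^{-2}\p_s^2+b_1\p_z+b_2\p_s,
\]
with smooth $b_1,b_2$. We write $\|\cdot\|$ for the norm of $L^2(M)$. Hardy's inequality $\|\eta/z\|\lesssim\|\nabla\eta\|$ on $H^1_0(M)$ is used freely. Implicit constants do not depend on $\delta$.

Dividing $u^\nu$, $f$ and $\nu$ by $\omega_0$ and using \eqref{scale}, we assume in this section that $\omega_0=1$. Let $\Psi(s,\cdot)$ be the inverse of $y\mapsto Z=\int_0^y\rmd y'/q$, so that $\Psi_Z=U$. The theorem follows from two propositions.

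\begin{prop}\label{prop:approx}
There is a function $\psi^a=e^\delta+\delta\chi(z)\Theta^\delta(s,z/\delta)$ which satisfies the boundary conditions in \eqref{stream} and has $\|\cN(\psi^a)\|\lesssim\delta^{18}$. Here $e^\delta$ and $\Theta^\delta$ are polynomials in $\delta$. The coefficients of $e^\delta$ are smooth with constant Laplacian, and those of $\Theta^\delta$ lie in $\cE$. Moreover $e^0=\psi_*$, $\p_Z\Theta^0=U-q_e$, and $\delta^{-1}\psi^a(s,\delta Z)\to\Psi$ in $C^\infty_{\rm loc}(\HH)$.
\end{prop}

It follows that $\Delta\psi^a$ is constant in $M'$, and that $\psi^a_z=(1-\chi)q_e+\chi U+O(z+\delta)$ in the collar. So, for small $d$ and $\delta$, we have in the collar
\be\label{psia}
\begin{gathered}
\psi^a_z\gtrsim1,\qquad|\psi^a_s|\lesssim z,\qquad|\p_s^i\p_z^j\psi^a|\lesssim1+\delta^{1-j}e^{-\gamma z/\delta},\\
|\p_s\Delta\psi^a|+\delta|\p_z\Delta\psi^a|\lesssim\delta^{-1}e^{-\gamma z/\delta}.
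\end{gathered}
\ee

\begin{prop}\label{prop:stab}
Let $\sL\phi=\{\psi^a,\Delta\phi\}+\{\phi,\Delta\psi^a\}-\delta^2\Delta^2\phi$. For small $\delta$ and all $\phi\in H^4\cap H^2_0(M)$,
\[
\|\phi\|_{H^2}\lesssim\delta^{-7/2}\|\sL\phi\|.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:suff}]
The operator $\sL:H^4\cap H_0^2\to L^2$ is a compact perturbation of $-\delta^2\Delta^2$. It is injective, and hence invertible. Elliptic regularity and \eqref{psia} give
\[
\delta^2\|\phi\|_{H^4}\lesssim\|\sL\phi\|+\|\phi\|_{H^3}+\delta^{-2}\|\phi\|_{H^1}.
\]
By interpolation and Proposition \ref{prop:stab}, $\|\phi\|_{H^4}\lesssim\delta^{-8}\|\sL\phi\|$. Also $\|\{\phi,\Delta\phi'\}\|\lesssim\|\phi\|_{H^4}\|\phi'\|_{H^4}$. Therefore
\[
\phi\mapsto-\sL^{-1}\big(\cN(\psi^a)+\{\phi,\Delta\phi\}\big)
\]
is a contraction of the ball $\|\phi\|_{H^4}\le\delta^9$ for small $\delta$. Its fixed point gives a solution $\psi^a+\phi$ of \eqref{stream}, which is smooth by elliptic regularity. Since $\|\phi\|_{C^2}\lesssim\delta^9$, all the assertions follow from the form of $\psi^a$ and from \eqref{psia}.
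\end{proof}

\subsection{The linearized layer in physical variables}
Let $\cF$ be the class of functions
\[
\Phi=c\,q_e(s)Z+h(s)+\Theta(s,Z),\qquad c\in\R,\quad h\in C^\infty(\T),\quad\Theta\in\cE .
\]
By Lemma \ref{lem:reg}, the change of variables $y\leftrightarrow Z$ preserves $\cE$, and $\Psi\in\cF$ with $c=1$. The chain rule gives
\[
Q_s-qQ_{yy}=2\big(\cP(\Psi)-q_eq_e'\big),\qquad \cP(\Psi):=\Psi_Z\Psi_{sZ}-\Psi_s\Psi_{ZZ}-\Psi_{ZZZ}.
\]
Thus $\cP(\Psi)=q_eq_e'$. The linearizations of $\cP$ and of $\p_Z\cP$ at $\Psi$ are
\[
\cP'\Phi=U\Phi_{sZ}+U_s\Phi_Z-\Psi_s\Phi_{ZZ}-U_Z\Phi_s-\Phi_{ZZZ},\qquad \cA=\p_Z\cP' .
\]
Linearizing the chain rule identity, or computing directly, we get
\be\label{conj}
\cL W=2\cP'\Phi\qquad\text{for}\qquad W=2(U\Phi_Z-U_Z\Phi)=2U^2(\Phi/U)_Z .
\ee
Here $\cL$ is the operator \eqref{Llin}, acting in the variables $(s,y)$.

Finally, $\cP(\lambda\Psi(s,\lambda Z))=\lambda^4q_eq_e'$. So $\Phi_{\rm sc}=\frac12(\Psi+Z\Psi_Z)$ solves $\cA\Phi_{\rm sc}=0$. It lies in $\cF$ with $c=1$, and $\Phi_{\rm sc}=0$, $\p_Z\Phi_{\rm sc}=f$ at $Z=0$.

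\begin{lem}\label{lem:linP}
{\rm(a)} For each $G\in\cE$ there is $\Phi\in\cF$ with $\cA\Phi=G$ and $\Phi=\Phi_Z=0$ at $Z=0$.

{\rm(b)} Let $\Phi=cq_eZ+\tilde\Phi$, where $\tilde\Phi_Z$, $\tilde\Phi_{sZ}$ and $e^{\gamma Z}\tilde\Phi_{ZZ}$ lie in $L^2(\HH)$. If $\cA\Phi=0$ in distributions and $\Phi=\Phi_Z=0$ at $Z=0$, then $c=0$ and $\Phi=0$.
\end{lem}

\begin{proof}
(a) By Proposition \ref{prop:nondeg} there are $W\in\cE$ and $c\in\R$ with $\cL W=-2\int_Z^\infty G$ and $W|_{Z=0}=-2cf^2$. Take
\[
\Phi=U\int_0^Z\frac{W}{2U^2}\,\rmd Z'+c\,\Phi_{\rm sc}.
\]

(b) The function $\Phi^\circ=\Phi-c\Phi_{\rm sc}$ has the same integrability as $\tilde\Phi$. At $Z=0$ it satisfies $\Phi^\circ=0$ and $\Phi^\circ_Z=-cf$. Hence, in $L^2(\T)$, $\Phi^\circ_Z$ decays exponentially, $\Phi^\circ$ is bounded, and $\Phi^\circ_s=O(\sqrt Z)$. So the first four terms of $\cP'\Phi^\circ$ lie in $L^2(\HH)$, and the fifth is the derivative of an $L^2$ function.

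The distribution $\cP'\Phi^\circ$ does not depend on $Z$. Pairing it with a test function translated to $Z=\infty$ shows that it vanishes. In particular $\Phi^\circ_{ZZZ}\in L^2$. By \eqref{conj}, $W=2U^2(\Phi^\circ/U)_Z$ is a strong solution of $\cL W=0$ with $W|_{y=0}=-2cf^2$, and it decays exponentially in $L^2(\T)$. Local regularity gives $W\in\cE$. Proposition \ref{prop:nondeg} yields $c=0$ and $W=0$, so $\Phi=0$.
\end{proof}

\subsection{The approximate solution}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
For $\Phi=cq_eZ+h+\Theta\in\cF$, let $H$ be the harmonic extension of $h$ to $M$. Put
\[
I_\delta\Phi=c\,\psi_*+\delta H+\delta\chi(z)\big[\Theta(s,Z)-\delta H_z(s,0)\,Ze^{-Z}\big]_{Z=z/\delta}.
\]
On $\p M$ we have $I_\delta\Phi=\delta\Phi|_{Z=0}$ and $\p_zI_\delta\Phi=\Phi_Z|_{Z=0}$. On bounded sets of $Z$, the function $\delta^{-1}I_\delta\Phi(s,\delta Z)$ is smooth down to $\delta=0$, where it equals $\Phi$. We take
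\[
\psi^a=\sum_{j=0}^{18}\delta^jI_\delta\Phi_j,\qquad \Phi_0=\Psi,\qquad \Phi_j\in\cF,\quad\Phi_j=\p_Z\Phi_j=0\text{ at }Z=0\ \ (j\ge1).
\]
Everything except the bound on $\cN(\psi^a)$ then holds.

Call a \emph{wall term} any finite sum of functions $\delta^ib(s,z)\Theta(s,z/\delta)$, with $i\ge0$, $\Theta\in\cE$, and $b$ smooth and supported in the collar. Then $\Delta\psi^a$ is a constant plus $\delta^{-1}$ times a wall term. Since $\p_s\psi_*$ is $z=\delta Z$ times a smooth function, $\delta\cN(\psi^a)$ is a wall term. Taylor expansion of each $b$ in $z$ gives, uniformly in the collar,
\[
\delta\cN(\psi^a)=\sum_{j=0}^{18}\delta^jR_j(s,z/\delta)+O(\delta^{19}),\qquad R_j\in\cE .
\]
In the variables $(s,Z)$, $\delta\cN$ acts on $\delta^{-1}\psi$ as a quadratic differential operator whose coefficients are smooth in $\delta$. At $\delta=0$ it equals $\p_Z\cP$. Hence $R_0=0$ and $R_j=\cA\Phi_j+R_j'$, where $R_j'$ depends only on $\Phi_0,\dots,\Phi_{j-1}$. Setting $\Phi_j=0$ shows that $R_j'\in\cE$. By Lemma \ref{lem:linP}(a) we can choose the $\Phi_j$ successively so that every $R_j$ vanishes.
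\end{proof}

\subsection{Interior vorticity estimates}\label{sec:int}
This subsection is used again in \S\ref{sec:nec}. Let $\psi$ be any smooth function which vanishes on $\p M$ and satisfies $|\nabla\psi|\le\Lambda$ and $\psi_z\ge1/\Lambda$ in the collar. Let $w\in H^2(M)$ solve
\be\label{adv}
\{\psi,w\}-\delta^2\Delta w=S.
\ee
In the collar we use the coordinates $(s,y)$ with $y=\psi/\delta$. In them
\be\label{vM}
\rmd x=\delta J\psi_z^{-1}\,\rmd s\,\rmd y,\qquad\{\psi,w\}\,\rmd x=\delta\,\p_sw\,\rmd s\,\rmd y .
\ee

Let $\zeta$ be Lipschitz, zero on $\p M$, a function of $y$ in the collar, and equal to one in $M'$. Multiply \eqref{adv} by $\zeta^2(w-m)$, where $m$ is any constant. The transport term drops out, leaving
\[
\delta^2\|\nabla(\zeta(w-m))\|^2=\delta^2\|(w-m)\nabla\zeta\|^2+\int S\zeta^2(w-m).
\]
By Hardy's inequality,
\be\label{cacc}
\|\zeta\nabla w\|\lesssim\|(w-m)\nabla\zeta\|+\delta^{-2}\|z\zeta S\| .
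\ee
For integers $0\le k\le k_*:=\lfloor d/(\Lambda\delta)\rfloor-1$, set
\[
\Sigma_k=\{z\le d,\ k<y<k+1\},\qquad M_k=M\setminus\{z\le d,\ y\le k\},
\]
\[
E_k=\delta^3\int_{M_k}|\nabla w|^2,\qquad\sigma_k=\delta^{-1}\int_{M_k}z^2S^2 .
\]
Choosing $\zeta$ to rise linearly from $0$ to $1$ across $\Sigma_k$, we obtain
\be\label{cacck}
E_{k+1}\lesssim\delta\|w-m\|_{L^2(\Sigma_k)}^2+\sigma_k\qquad(k<k_*).
\ee

\begin{lem}[Exponential homogenization]\label{lem:hom}
Suppose that $E_1\lesssim1$ and that $\sigma_k\lesssim e^{-\gamma k}+\epsilon^2\delta^5$ for $1\le k\le k_*$. Let $\bar w$ be the mean of $w$ over $M'$. Then, for all $R\ge\Lambda$,
\[
\|z(w-\bar w)\|_{L^2(z>R\delta)}\lesssim\delta^{1/2}(e^{-\gamma R}+\epsilon).
\]
\end{lem}

\begin{proof}
Fix $\varrho\in C_c^\infty(0,1)$ with integral one, and let $1\le k<k_*$. Put $\mu(s)=\int\varrho(y-k)w\,\rmd y$, and let $m$ be the mean of $\mu$. Let $g$ be the mean-zero primitive of $\mu-m$. The function $\theta=\varrho(y-k)g(s)$ obeys
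\[
\|\theta\|+\delta\|\nabla\theta\|\lesssim\delta^{1/2}\|\mu-m\|_{L^2(\T)}.
\]
Testing \eqref{adv} with $\theta$ and using \eqref{vM},
\[
\delta\|\mu-m\|_{L^2(\T)}^2=\delta^2\int\nabla w\cdot\nabla\theta-\int S\theta .
\]
Hence $\delta^{1/2}\|\mu-m\|_{L^2(\T)}\lesssim\delta\|\nabla w\|_{L^2(\Sigma_k)}+\|S\|_{L^2(\Sigma_k)}$.

Poincar\'e's inequality in $y$ gives $\|w-\mu\|_{L^2(\Sigma_k)}\lesssim\delta\|\nabla w\|_{L^2(\Sigma_k)}$. Since $z\gtrsim\delta$ on $\Sigma_k$, we conclude that
\[
\delta\|w-m\|^2_{L^2(\Sigma_k)}\lesssim E_k-E_{k+1}+\sigma_k.
\]
Together with \eqref{cacck}, this gives $E_{k+1}\le\frac{C}{C+1}E_k+\sigma_k$ for some constant $C$. Therefore $E_k\lesssim e^{-\gamma k}+\epsilon^2\delta^5$.

Since $z$ is bounded on $M$, we may assume $R\delta\le d$ after decreasing $\gamma$. We have $z\le\Lambda(k+1)\delta$ on $\Sigma_k$, and $z\lesssim k_*\delta$ everywhere. Thus
\[
\delta^{-1}\int_{z>R\delta}z^4|\nabla w|^2\lesssim\sum_{\max(1,R/\Lambda-2)\le k\le k_*}k^4E_k\lesssim e^{-\gamma R}+\epsilon^2 .
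\]
The same integral controls $v=w-\bar w$ in $H^1(M')$ by Poincar\'e's inequality, and so it controls the trace of $v$ on $z=d$. The lemma now follows from
\[
\int_{R\delta}^dz^2v^2\,\rmd z\le\frac{d^3}3v(s,d)^2+\frac23\int_{R\delta}^dz^3|v||v_z|\,\rmd z
\]
and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Stability estimates}\label{sec:stab}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We first split off the constant vorticity mode. The function
\[
\phi_1=\psi_*-\chi q_ez\,e^{-z/\delta}
\]
lies in $H^2_0$ and satisfies $\|\phi_1\|_{H^2}\lesssim\delta^{-1/2}$. By \eqref{psia}, $\sL\phi_1$ is supported in the collar, and $|\sL\phi_1|\lesssim\delta^{-1}e^{-\gamma z/\delta}$. Write $\phi=c\phi_1+\varphi$, with $c$ chosen so that $w=\Delta\varphi$ has mean zero on $M'$. With $F=\sL\phi$,
\be\label{weq}
\{\psi^a,w\}+\{\varphi,\Delta\psi^a\}-\delta^2\Delta w=F_1:=F-c\,\sL\phi_1 .
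\ee
Put $g=\chi\varphi_s\in H_0^1(M)$, and define
\[
X=\delta^{-1/2}\|\nabla\varphi\|,\qquad B=\delta^{1/2}\|w\|,\qquad A=\delta^{-1/2}\|\nabla g\| .
\]
Since $\|\varphi\|_{H^2}\lesssim\|w\|$, it suffices to prove that $|c|+X+B+A\lesssim\delta^{-3}\|F\|$. If this fails, there is a sequence $\delta\to0$ along which
\[
|c|+X+B+A=1,\qquad\|F\|=o(\delta^3).
\]
We show that all four quantities tend to zero. Along the sequence,
\be\label{aux}
\|zF_1\|\lesssim\delta^{1/2}(|c|+o(1)),\qquad \|\delta^{-1}e^{-\gamma z/\delta}\varphi_s\|_{L^2(z\le d)}\lesssim\|g/z\|+\|\nabla\varphi\|\lesssim\delta^{1/2}.
\ee
The second bound holds for each fixed $\gamma>0$.

\medskip
\noindent\textit{Step 1: Decay of the vorticity.}
Apply \S\ref{sec:int} with $\psi=\psi^a$ and $S=F_1-\{\varphi,\Delta\psi^a\}$. The function $S-F$ is supported in the collar, where
\[
|S-F|\lesssim\delta^{-1}e^{-\gamma z/\delta}\big(|c|+|\varphi_z|+\delta^{-1}|\varphi_s|\big).
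\]
Since $z\gtrsim k\delta$ on $M_k$, \eqref{aux} gives $\sigma_k\lesssim e^{-\gamma k}+o(\delta^5)$. Also $E_1\lesssim1$, by \eqref{cacck} with $k=m=0$. Lemma \ref{lem:hom} yields, for each large $R$,
\be\label{tail}
\delta^{-1/2}\|zw\|_{L^2(z>R\delta)}\lesssim e^{-\gamma R}+o(1).
\ee

\medskip
\noindent\textit{Step 2: $c$ and $X$ estimates.}
Let $\varphi^\delta(s,Z)=\delta^{-1}\varphi(s,\delta Z)$ for $Z<d/(2\delta)$. The functions $\varphi^\delta_Z$, $\varphi^\delta_{ZZ}$ and $\varphi^\delta_{sZ}$ are bounded in $L^2$ by multiples of $X$, $B$ and $A$. Moreover $\varphi^\delta=\varphi^\delta_Z=0$ at $Z=0$. Along a subsequence, $c\to c_0$, and $\varphi^\delta$, $\varphi^\delta_Z$ converge to some $\varphi^0$, $\varphi^0_Z$ weakly in $H^1_{\rm loc}(\HH)$ and strongly in $L^2_{\rm loc}(\HH)$.

Since $\delta w(s,\delta Z)\to\varphi^0_{ZZ}$ in distributions, \eqref{tail} shows that $e^{\gamma Z}\varphi^0_{ZZ}\in L^2$. In the variables $(s,Z)$, the coefficients of $\delta\sL$, acting on $\delta^{-1}\phi$, converge in $C^\infty_{\rm loc}$ to those of $\cA$. Hence
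\[
\Phi=\lim\delta^{-1}\phi(s,\delta Z)=\varphi^0+c_0q_eZ(1-e^{-Z})
\]
satisfies the hypotheses of Lemma \ref{lem:linP}(b). So $c_0=0$ and $\varphi^0=0$. Now
\[
X^2=-\delta^{-1}\int\varphi w\lesssim\|\varphi^\delta\|_{L^2(Z<R)}B+X\,\delta^{-1/2}\|zw\|_{L^2(z>R\delta)}\lesssim e^{-\gamma R}+o(1).
\]
Since $R$ is arbitrary, $X\to0$.

\medskip
\noindent\textit{Step 3: $B$ estimate.}
Multiply \eqref{weq} by $\varphi$, and note that $\int\{\varphi,\Delta\psi^a\}\varphi=0$. With $u^a=(\p_2\psi^a,-\p_1\psi^a)$, we get
\[
\delta^2\|w\|^2=\int\p_i\varphi\,\p_iu^a_j\,\p_j\varphi-\int F_1\varphi .
\]
By \eqref{psia}, the only unbounded second derivative of $\psi^a$ is $\psi^a_{zz}$, and it multiplies $\varphi_s\varphi_z$. By \eqref{aux}, the right side is therefore $O(\delta X)$. Thus $B^2\lesssim X\to0$. Combining this with \eqref{tail}, we also have
\be\label{zw}
\delta^{-1/2}\|zw\|\to0 .
\ee

\medskip
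\noindent\textit{Step 4: $A$ estimate.}
Let $\su=\psi^a_z$, so that $|\su_s|\lesssim1$ and $|\su_z|\lesssim1/z$. Multiply \eqref{weq} by $\eta=\chi g/\su\in H^2_0(M)$, which satisfies $\|\nabla\eta\|+\|\eta/z\|\lesssim\delta^{1/2}$. Writing $\iint$ for integration in $\rmd s\,\rmd z$, we obtain
\[
\underbrace{\iint\chi g\,w_s-\iint\frac{\p_z\Delta\psi^a}{\su}g^2}_{I_1}\ \underbrace{-\iint\psi^a_sw_z\eta}_{I_2}\ +\underbrace{\iint\varphi_z\,\p_s\Delta\psi^a\,\eta}_{I_3}\ \underbrace{-\,\delta^2\int w\Delta\eta}_{I_4}=\int F_1\eta .
\]
The right side is $o(\delta)$ by \eqref{aux}.

For $I_1$, we have $\p_z\Delta\psi^a=\su_{zz}+O(1/z)$ and $\chi w_s=g_{zz}+(J^{-2}g_s)_s+\mathcal R$, where
\[
\mathcal R=-2\chi'\varphi_{sz}-\chi''\varphi_s+\chi(b_1\varphi_z+b_2\varphi_s)_s,\qquad|g\mathcal R|\lesssim|\nabla\varphi|\big(|\nabla g|+|\nabla\varphi|\big).
\]
Therefore
\[
-I_1=\iint\Big(g_z^2+\frac{\su_{zz}}{\su}g^2+J^{-2}g_s^2\Big)+O(\delta X)=\iint\Big(\su^2\big[(g/\su)_z\big]^2+J^{-2}g_s^2\Big)+O(\delta X).
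\]
We have $g_z=\su(g/\su)_z+\su_z(g/\su)$. Hardy's inequality for $g/\su$ thus shows that the last integral is $\gtrsim\delta A^2$.

Next, by \eqref{psia} and \eqref{zw},
\[
|I_2|=\Big|\iint w\,(\psi^a_s\eta)_z\Big|\lesssim\|zw\|\big(\|\nabla\eta\|+\|\eta/z\|\big)=o(\delta),\qquad|I_3|\lesssim\|\nabla\varphi\|\|\eta/z\|=o(\delta).
\]

For $I_4$, write $\eta=m\varphi_s$ with $m=\chi^2/\su$. Then $\Delta\eta=mw_s+\mathcal R'$, where
\[
\mathcal R'=m[\Delta,\p_s]\varphi+2\nabla m\cdot\nabla\varphi_s+\varphi_s\Delta m .
\]
Here $|\nabla^jm|\lesssim1+\delta^{-j}e^{-\gamma z/\delta}$ for $j=1,2$. So \eqref{aux} gives $\|\mathcal R'\|\lesssim\|\varphi\|_{H^2}+\delta^{-1}\|\nabla g\|+\delta^{-1/2}\lesssim\delta^{-1/2}$. Also
\[
\int mww_s\,\rmd x=-\frac12\iint(mJ)_sw^2=O(\|w\|^2).
\]
Hence $|I_4|\lesssim\delta B=o(\delta)$.

Altogether $A\to0$. This contradicts $|c|+X+B+A=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:nec}: Necessity}\label{sec:nec}

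Let $\psi$ be the streamfunctions of an attached sequence, and let $w=\Delta\psi$. We decrease $d$ so that $\p_z\psi_*\gtrsim1$ in the collar. Then \S\ref{sec:int} applies with $S=0$.

\subsection{The outer flow}
In the collar let $\zeta=\min(y,1)$ and $\xi=\max(0,\min(y,2-y))$. Extend them to $M'$ by $1$ and $0$. Inequality \eqref{cacc}, with the cutoff $\zeta^2$, gives $\|\zeta^2\nabla w\|\lesssim\delta^{-1}\|\xi w\|$. The support of $\xi$ has area $O(\delta)$, so
\[
\|\xi w\|^2=-\int\nabla(\xi^2w)\cdot\nabla\psi\lesssim\delta^{1/2}\big(\|\zeta^2\nabla w\|+\delta^{-1}\|\xi w\|\big)\lesssim\delta^{-1/2}\|\xi w\| .
\]
Hence $E_1\lesssim1$. Put $c_\nu=-\bar w$ and $\varphi=\psi-c_\nu\psi_*$, so that $\Delta\varphi=w-\bar w$. Lemma \ref{lem:hom} gives the first of the bounds
\be\label{dec}
\|z\Delta\varphi\|_{L^2(z>R\delta)}\lesssim\delta^{1/2}e^{-\gamma R}\quad(R\ge\Lambda),\qquad\int_{z>\Lambda\delta}z|\Delta\varphi|\lesssim\delta .
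\ee
The second follows by summing the first over strips of width $\delta$.

Let $\xi_1=\xi_1(z/\delta)$ be a cutoff which vanishes for $z<\Lambda\delta$ and equals one for $z>2\Lambda\delta$. Where $z<2\Lambda\delta$, we have $|\nabla\varphi|+|\varphi|/\delta\lesssim1+|c_\nu|$. The identity
\[
\|\nabla(\xi_1\varphi)\|^2=\|\varphi\nabla\xi_1\|^2-\int\xi_1^2\varphi\Delta\varphi,
\]
together with \eqref{dec} and Hardy's inequality, now gives $\|\nabla\varphi\|\lesssim\delta^{1/2}(1+|c_\nu|)$. Since $\psi_z$ and $\p_z\psi_*$ are both comparable to one in the collar, it follows for small $\delta$ that
\be\label{outer}
1\lesssim c_\nu\lesssim1,\qquad\|u^\nu-c_\nu u_*\|=\|\nabla\varphi\|\lesssim\delta^{1/2}.
\ee
By uniqueness of the layer, it remains to show that every limit point $\omega$ of $c_\nu$ is the vorticity of a layer. We pass to a subsequence with $c_\nu\to\omega$.

\subsection{Dissipation estimate}
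Let $h_0=\chi fz$, and test \eqref{stream} with $\psi-h_0\in H_0^2$. Using $\int\{\psi,h_0\}=0$, we get
\[
\delta^2\int w(w-\Delta h_0)=\int w\{\psi,h_0\}=c_\nu\int\Delta\varphi\,\{\psi_*,h_0\}+\int\Delta\varphi\,\{\varphi,h_0\}.
\]
After integration by parts, the last integral is $O(\|\nabla\varphi\|^2)$. There are no boundary terms, because $\varphi$ and $h_0$ vanish on $\p M$.

The smooth function $h=\{\psi_*,h_0\}$ is $O(z)$. So $\int\xi_1h\Delta\varphi=O(\delta)$ by \eqref{dec}, and
\[
\int(1-\xi_1)h\Delta\varphi=-\int\nabla\big((1-\xi_1)h\big)\cdot\nabla\varphi=O(\delta).
\]
Thus $\delta^2\|w\|^2\lesssim\delta$. By elliptic regularity, and by \eqref{cacc} with $\zeta=\min(1,\Lambda\psi/\ell)$,
\be\label{diss}
\|\psi\|_{H^2}\lesssim\delta^{-1/2},\qquad\|\nabla w\|_{L^2(z>\ell)}\lesssim\ell^{-1}\delta^{-1/2}\quad(0<\ell<d).
\ee

\subsection{Flow angle estimate}
In the collar, let $\vartheta$ be the angle from $\hat\tau$ to $u=u^\nu$. It vanishes on $\p M$, and by \eqref{att} it stays in a compact subinterval of $(-\pi/2,\pi/2)$. By \eqref{diss}, both $\nabla\vartheta$ and $\vartheta/z$ are $O(\delta^{-1/2})$ in $L^2(z<d)$. We have
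\[
{\rm div}\big(|u|^2(\nabla\vartheta+\kappa\nabla s)\big)={\rm div}(u_1\nabla u_2-u_2\nabla u_1)=u\cdot\nabla\omega^\nu=-\delta^2\Delta w .
\]
Let $\xi_2$ be $\chi$ times the function which is $0$ for $z\le\delta^{3/2}$, is $1$ for $z\ge\delta^{5/4}$, and is affine in $\log z$ in between. Testing with $\xi_2^2\vartheta$ and using \eqref{diss},
\be\label{angle}
\int_{\delta^{5/4}<z<d/2}|\nabla\vartheta|^2\lesssim1+\|\vartheta\nabla\xi_2\|^2+\delta^4\|\nabla w\|^2_{L^2(z>\delta^{3/2})}\lesssim\frac1{\delta|\log\delta|^2}.
\ee
Integrating in $z$ from the wall, we find for each fixed $R$ that
\be\label{angle2}
\sup_{z\le R\delta}\|\vartheta(\cdot,z)\|_{L^2(\T)}\lesssim\delta^{1/8}+R^{1/2}|\log\delta|^{-1}\to0 .
\ee

\subsection{Passage to the limit}
From now on, regard $q_\delta=\psi_z$ and $\Omega_\delta=\delta w$ as functions of $(s,y)$, and take all norms in these variables. By \eqref{diss}, $\Omega_\delta$ and $\delta\nabla^2\psi$ are bounded in $L^2$. Also $\delta^2\nabla w$, and hence $\p_y\Omega_\delta$, is bounded in $L^2(y>\epsilon)$ for each $\epsilon>0$. By \eqref{angle2}, $\vartheta\to0$ in $L^2_{\rm loc}(\HH)$. By \eqref{vM}, the vorticity equation reads
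\[
\p_s\Omega_\delta=\p_yG_1+\delta\,\p_sG_2,\qquad G_1=\frac{J}{q_\delta}\,\delta^2\nabla w\cdot\nabla\psi,\qquad G_2=\frac J{q_\delta}\,\delta^2\nabla w\cdot\nabla s .
\]
Both $G_i$ are bounded in $L^2_{\rm loc}(y>0)$. Since $\psi_s=-J\psi_z\tan\vartheta$, we have $G_1-q_\delta\p_y\Omega_\delta\to0$ in $L^1_{\rm loc}(y>0)$.

The equation shows that each smooth average of $\Omega_\delta$ in $y$ is bounded in $H^1(\T)$, up to an error $O(\delta)$ in $L^2(\T)$. With the bound on $\p_y\Omega_\delta$, this makes $\Omega_\delta$ precompact in $L^2_{\rm loc}(y>0)$. Along a subsequence, $\Omega_\delta\to\Omega$ there, and therefore also in $L^1_{\rm loc}(\HH)$. The limit satisfies $\Omega\in L^2(\HH)$ and $\Omega_y\in L^2(y>\epsilon)$.

Next,
\[
\tfrac12\p_yq_\delta^2=\delta\psi_{zz}=\Omega_\delta-\delta J^{-2}\psi_{ss}+O(\delta),\qquad|\psi_{ss}|\lesssim1+|\nabla\vartheta|+|\vartheta||\nabla^2\psi| .
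\]
The function $\delta\nabla\vartheta$ is bounded in $L^2$, and by \eqref{angle} it tends to zero in $L^2$ outside a shrinking strip. So $\delta\psi_{ss}\to0$ in $L^1_{\rm loc}(\HH)$. As $q_\delta(s,0)=f$, it follows that $q_\delta\to q$ in $L^2_{\rm loc}(\HH)$, where
\[
q^2=f^2+2\int_0^y\Omega,\qquad1/\Lambda\le q\le\Lambda .
\]
We can now pass to the limit and obtain $\Omega_s=(q\Omega_y)_y$.

By \eqref{outer}, $Q=q^2-\omega^2q_e^2$ lies in $L^2(\HH)$. Since $Q_y=2\Omega$, the distribution $Q_s-qQ_{yy}$ does not depend on $y$. Translating a test function to $y=\infty$ shows that it vanishes. Equivalently,
\[
q_s=(qq_y)_y+\omega^2q_eq_e'/q,\qquad q_y\in L^2(\HH),\qquad q|_{y=0}=f .
\]
This equation is uniformly parabolic in divergence form, with a bounded source. By the De Giorgi--Nash theorem \cite[Chapter III, \S10]{LSU}, $q$ is uniformly H\"older continuous on $\HH$. Hence $Q\to0$ uniformly as $y\to\infty$, and $Q$ is a classical solution by Schauder theory. So $(\omega,q)$ is a layer. By Theorem \ref{thm:layer}(i) and \eqref{outer}, the whole sequence converges to $\omega_0u_*$ in $L^2(M)$. \qed

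\appendix

\section{The index of the Dirichlet problem}\label{app}

We show that $T=(\cL,\,\cdot\,|_{y=0}):E\to Y$ is Fredholm of index $-1$ for small $\gamma$.

First take $\cL_0=\p_s-a_\infty\p_y^2$. In the time $\int a_\infty\,\rmd s$, which has some period $\mathsf T$, the problem becomes the heat equation with source $F$ and boundary value $b$. For $k\neq0$, let $\mu_k^2=2\pi ik/\mathsf T$ with ${\rm Re}\,\mu_k=\sqrt{\pi|k|/\mathsf T}$. The $k$th Fourier mode has the unique decaying solution
\[
W_k=b_ke^{-\mu_ky}+\int_0^\infty\frac{e^{-\mu_k|y-y'|}-e^{-\mu_k(y+y')}}{2\mu_k}\,F_k(y')\,\rmd y'.
\]
If $2\gamma<\sqrt{\pi/\mathsf T}$, then $e^{\gamma y}|W_k|\lesssim|b_k|+|k|^{-1}\|e^{\gamma y}F\|_{L^\infty}$, which is square summable in $k$. The zero mode must be
\[
W_0=-\int_y^\infty(y'-y)F_0(y')\,\rmd y',
\]
and this imposes one linear condition on $(F,b)$. Local Schauder estimates upgrade the weighted $L^2$ bound to $W\in E$. So the model operator $T_0$ is injective, with closed range of codimension one.

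Now let $T_t=(1-t)T_0+tT$ for $0\le t\le1$. The coefficients of $\cL-\cL_0$ are small for large $y$. Apply $\|W\|_E\lesssim\|T_0W\|_Y$ to $W$ cut off to large $y$, and use local Schauder estimates elsewhere. This gives, for some $R$,
\[
\|W\|_E\lesssim\|T_tW\|_Y+\|W\|_{L^\infty(y<R)} .
\]
The last term is compact on $E$, so each $T_t$ has a finite-dimensional kernel and closed range. The index is constant along a continuous path of such operators \cite[Chapter IV, \S5]{Ka}. Hence $T=T_1$ has index $-1$.

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, The zero set of a solution of a parabolic equation, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{Ba} G. K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, J. Fluid Mech. 1 (1956), 177--190.

\bibitem{CFLZ} Z. Chen, M. Fei, Z. Lin and J. Zhao, Prandtl--Batchelor flows with a point vortex on a disk, arXiv:2410.07759.

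\bibitem{DIN} T. D. Drivas, S. Iyer and T. T. Nguyen, The Feynman--Lagerstrom criterion for boundary layers, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2308.15447.

\bibitem{DLZ} Y. Du, B. Lou and M. Zhou, Nonlinear diffusion problems with free boundaries: convergence, transition speed and zero number arguments, SIAM J. Math. Anal. 47 (2015); arXiv:1501.06258.

\bibitem{FGLT} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on a disk, Comm. Math. Phys. 397 (2023), 1103--1161.

\bibitem{FGLT2} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on an annulus, Adv. Math. (2024); arXiv:2111.07114.

\bibitem{FL} R. P. Feynman and P. A. Lagerstrom, Remarks on high Reynolds number flows in finite domains, Proc. IX International Congress on Applied Mechanics, vol. 3 (1956), 342--343.

\bibitem{GXX} C. Gui, C. Xie and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit, arXiv:2601.08647.

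\bibitem{GN} Y. Guo and T. T. Nguyen, Prandtl boundary layer expansions of steady Navier--Stokes flows over a moving plate, Ann. PDE 3 (2017); arXiv:1411.6984.

\bibitem{HN} F. Hamel and N. Nadirashvili, A Liouville theorem for the Euler equations in the plane, Arch. Ration. Mech. Anal. 233 (2019), 599--642.

\bibitem{JT} Z. Jia and T. Tao, Prandtl--Batchelor flow in a periodic channel with counter-moving walls, arXiv:2611.34443.

\bibitem{Ka} T. Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.

\bibitem{Kim} S.-C. Kim, On Prandtl--Batchelor theory of a cylindrical eddy: existence and uniqueness, Z. Angew. Math. Phys. 51 (2000), 674--686.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc., 1968.

\bibitem{Li} G. M. Lieberman, Second Order Parabolic Differential Equations, World Scientific, 1996.

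\bibitem{Pr} L. Prandtl, \"Uber Fl\"ussigkeitsbewegung bei sehr kleiner Reibung, Verh. III. Internat. Math.-Kongr., Heidelberg (1904), 484--491.

\bibitem{Re} M. Renardy, On non-existence of steady periodic solutions of the Prandtl equations, J. Fluid Mech. 717 (2013), R7.

\bibitem{Wo} W. W. Wood, Boundary layers whose streamlines are closed, J. Fluid Mech. 2 (1957), 77--87.

\end{thebibliography}

\end{document}
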